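\documentclass[12pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\title{The Brezis-Coron theorem for $n$-harmonic maps and its critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{trm}{Theorem}
\newtheorem{prop}[trm]{Proposition}
\newtheorem{cor}[trm]{Corollary}
\newtheorem{lemma}[trm]{Lemma}
\newtheorem{OP}{Open problem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\de}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\maketitle

\begin{abstract}
Brezis-Coron and Jost proved that, for maps from a planar domain into $S^2$ with non-constant boundary values, the Dirichlet energy has a minimizer in one of the two homotopy classes adjacent to that of the absolute minimizer. We determine the dimensions in which this remains true for the $n$-energy of maps from $\Omega\subset\R^n$ into $S^n$. It is true for $n=3$, where moreover \emph{every} class contains a minimizer as soon as the differential of the boundary datum has rank one at some point. It is false for every $n\ge4$ and every smooth bounded domain: for an explicit smooth datum, changing the degree always costs strictly more than the energy of a bubble, and neither adjacent class contains a minimizer.
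\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a smooth bounded domain and let $g:\de\Omega\to S^n$ be smooth. Consider the conformally invariant energy
$$E(v):=\int_\Omega|\nabla v|^ndx,\qquad v\in\W:=\{v\in W^{1,n}(\Omega,S^n): v|_{\de\Omega}=g\},$$
and fix an absolute minimizer $\underline u$ of $E$ in $\W$. Set $Jv:=\det(v,\de_1v,\dots,\de_nv)$. The number
$$\deg v:=\frac1{|S^n|}\int_\Omega(Jv-J\underline u)\,dx$$
is an integer, being the degree of the map obtained by gluing $v$ to $\underline u$ along $\de\Omega$, see \cite{BN}. It labels the homotopy classes relative to the boundary. We write
$$\W_d:=\{v\in\W:\deg v=d\},\qquad m_d:=\inf_{\W_d}E,\qquad \Lambda:=n^{\frac n2}|S^n|.$$
A minimizer in $\W_d$ is an $n$-harmonic extension of $g$. The classes $\W_d$ are not weakly closed, since a sequence can lose degree by forming conformal bubbles, each of energy $\Lambda$. In dimension two one nevertheless has:

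\begin{thmx}[Brezis-Coron \cite{BC}, Jost \cite{jost}]\label{trmBC}
If $n=2$ and $g$ is not constant, then at least one of $m_1$ and $m_{-1}$ is attained.
\end{thmx}

It is easy to see that $m_{\pm1}\le m_0+\Lambda$ in any dimension. The heart of Theorem \ref{trmBC} is the strict inequality
\begin{equation}\label{strict}
\min\{m_1,m_{-1}\}<m_0+\Lambda,
\end{equation}
obtained by attaching a small bubble to $\underline u$ at a point where $\nabla\underline u\neq0$. The computation uses that the energy is quadratic: the interaction of $\underline u$ with the bubble is bilinear, and a rotation of the bubble gives it the desired sign. The classes containing a minimizer were later determined completely. We recall a part of that result.

\begin{thmx}[Soyeur \cite{soy}, Qing \cite{qing}, Kuwert \cite{kuw}]\label{trmK}
Let $\Omega\subset\R^2$ be the unit disk. If $g$ has neither a holomorphic nor an anti-holomorphic extension $\Omega\to S^2$, then $m_d$ is attained for every $d\in\Z$.
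\end{thmx}

For $n\ge3$ the loss of compactness of minimizing sequences was described by Duzaar and Kuwert \cite{DK}. Existence results for $n$-harmonic maps on closed manifolds can be found in \cite{riv} and, more recently, in \cite{DL,MMS}. To our knowledge, however, the validity of \eqref{strict} and of Theorem \ref{trmBC} had not been decided in any dimension $n\ge3$. The difficulty is that in the neck joining $\underline u$ to the bubble the two gradients have the same size, so that their interaction is nonlinear already at leading order.

\medskip

We settle this question for all $n\ge 3$. The answer rests on two energy estimates, which go in opposite directions. The first one says that in dimension three a bubble can be attached for less than $\Lambda$.

\begin{trm}\label{trm3}
There is an absolute constant $K$ with the following property. Let $n=3$ and $s\in\{-1,1\}$. Let $u\in\W_d$ be of class $C^1$ near a point $x_0\in\Omega$ at which
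\begin{equation}\label{nonqr}
|\nabla u(x_0)|^3>Ks\,Ju(x_0).
\end{equation}
Then there exists $v\in\W_{d+s}$ with $E(v)<E(u)+\Lambda$.
\end{trm}

This yields analogs of Theorems \ref{trmBC} and \ref{trmK}, with quasiregular maps in the role of holomorphic ones.

\begin{trm}\label{trmex}
Let $n=3$.
\begin{itemize}
\item[(i)] If $g$ is not constant, then \eqref{strict} holds and at least one of $m_1$, $m_{-1}$ is attained.
\item[(ii)] If some $m_d$ is not attained, then there are $u\in\W\cap C^0(\bar\Omega)$ and $s\in\{-1,1\}$ with
\begin{equation}\label{qr}
|\nabla u|^3\le Ks\,Ju\quad\text{a.e. in }\Omega.
\end{equation}
\item[(iii)] If the differential of $g$ has rank exactly one at some point of $\de\Omega$, then $m_d$ is attained for every $d\in\Z$.
\end{itemize}
\end{trm}

For the second estimate let $e_0,\dots,e_n$ be the standard basis of $\R^{n+1}$ and set
\begin{equation}\label{defue}
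u_\ve(x):=\cos(\ve x_1)e_0+\sin(\ve x_1)e_1,\qquad g_\ve:=u_\ve|_{\de\Omega}.
\end{equation}
If $0<\ve\diam\Omega<\pi$, then on each segment of $\Omega$ parallel to the $x_1$-axis $u_\ve$ is the only shortest constant-speed path between its end values. By Jensen's inequality on these segments, $u_\ve$ is the unique absolute minimizer for the datum $g_\ve$, and $m_0=\ve^n|\Omega|$.

\begin{trm}\label{trm4}
For every $n\ge4$ there is $\ve_n\in(0,\pi)$ such that, if $0<\ve\diam\Omega<\ve_n$ and $g=g_\ve$, then
$$E(v)>m_0+\Lambda\quad\text{for every }v\in\W\text{ with }\deg v\ne0.$$
\end{trm}

Thus the same boundary datum behaves in opposite ways in low and high dimension.

\begin{cor}\label{cor}
Let $g=g_\ve$ with $\ve>0$ small. If $n=3$, every $m_d$ is attained. If $n\ge4$, then $m_1=m_{-1}=m_0+\Lambda$ and neither $m_1$ nor $m_{-1}$ is attained. In particular Theorem \ref{trmBC} holds in dimension $n\ge2$ if and only if $n\le3$.
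\end{cor}

For $n\ge4$ we make no claim about the attainment of $m_d$ when $|d|\ge2$.

\begin{OP}
Given $D\ge2$, is it true that for $n$ large, $\ve$ small and $g=g_\ve$, no class with $1\le|d|\le D$ contains a minimizer?
\end{OP}

Let us explain informally where the threshold comes from. In the coordinates $x=e^t\omega$, $\omega\in S^{n-1}$, a neck is roughly a map $M(t)\omega$. The matrix $M(t)$ has to turn from the direction of an orthogonal matrix (the tail of the bubble) to the direction of $\nabla\underline u(x_0)$. The energy of the neck is bounded below by a multiple of $\int|M|^{n-1}|\dot M|dt$, which is the length of the path $M$ in a conical metric where all angles are multiplied by $n$. A path through the vertex corresponds to the energy $m_0+\Lambda$, and a shorter one exists exactly when the angle between the two directions is less than $\pi/n$. The least angle between a matrix of rank one and an orthogonal matrix is $\arccos(1/\sqrt n)$, and
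$$\arccos\frac1{\sqrt n}<\frac\pi n\quad\Longleftrightarrow\quad n\le3.$$
For Theorem \ref{trm3} we must show that the gap between energy and length does not use up the margin between $54.7^\circ$ and $60^\circ$. For Theorem \ref{trm4} we must turn this picture into a lower bound for arbitrary maps, with no error term. Replacing an action by a length is the classical Maupertuis-Jacobi principle, and the conical geometry it produces for homogeneous potentials is familiar from the study of collisions in celestial mechanics.

\medskip

In Section \ref{sec2} we derive Theorem \ref{trmex} and Corollary \ref{cor} from the two energy estimates, which are then proved in Sections \ref{sec3} and \ref{sec4}. Two further questions are stated at the end.

\paragraph{Notations} Matrices carry the scalar product $\langle A,B\rangle=\tr(A^TB)$ and the corresponding norm $|A|$. The angle between two non-zero vectors of a real Hilbert space is $\angle(\cdot,\cdot)\in[0,\pi]$; it satisfies the triangle inequality. For a function $f$ on $S^{n-1}$ we denote by $[f]$ its mean value and set $f^\circ:=f-[f]$. We write $E(v;G)$ for the energy of $v$ on a set $G$, and a dot for the derivative in $t$.

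\section{Proof of Theorem \ref{trmex} and Corollary \ref{cor} using Theorems \ref{trm3} and \ref{trm4}}\label{sec2}

The following facts are well known, compare \cite{BC,DK}. We include short proofs.

\begin{prop}\label{propbasic}
Let $n\ge2$ and $d\in\Z$.
\begin{itemize}
\item[(a)] $m_d\le m_k+\Lambda|d-k|$ for every $k\in\Z$.
\item[(b)] There is $k\in\Z$ such that $m_k$ is attained and $m_d=m_k+\Lambda|d-k|$. In particular $m_d$ is attained if $m_d<m_0+\Lambda$.
\item[(c)] Every minimizer in $\W_d$ belongs to $C^1(\Omega)\cap C^0(\bar\Omega)$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Any $v\in\W_k$ is a strong limit of maps in $\W_k$ which are smooth near an interior point \cite{SU}, and hence of maps which are constant on a small ball. In this ball we paste a map of degree $\pm1$ with constant boundary value and energy arbitrarily close to $\Lambda$ (a truncated stereographic projection, see e.g.\ \cite[Proposition 3.1]{FI}). This gives $m_{k\pm1}\le m_k+\Lambda$, and we iterate.

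(b) Let $(v_j)\subset\W_d$ be a minimizing sequence converging weakly to some $v\in\W_k$. For $s=\pm1$, $y\in\R^{n+1}$ and $X\in\R^{(n+1)\times n}$ consider the integrand
$$|X|^n-s\,n^{\frac n2}\det\Big(\frac{y}{\max\{1,|y|\}},X\Big).$$
It is continuous and polyconvex in $X$. By Hadamard's inequality it lies between $0$ and $2|X|^n$. Integrals of continuous quasiconvex integrands with such bounds are weakly lower semicontinuous in $W^{1,n}$ \cite{AF}. Hence $m_d\ge E(v)+s\Lambda(d-k)$ for both signs, and comparing with (a) we get $E(v)=m_k=m_d-\Lambda|d-k|$. If $m_d<m_0+\Lambda$, this forces $k=d$.

(c) Let $u$ be a minimizer and $B$ a ball with $E(u;B\cap\Omega)<\Lambda/2$. If $v\in\W$ agrees with $u$ outside $B$ and has less energy, then $|Jv|\le n^{-n/2}|\nabla v|^n$ and the same bound for $u$ give $|\deg v-\deg u|<1$, a contradiction. So $u$ is locally minimizing with no topological constraint. For the $n$-energy in dimension $n$ and smooth data, such maps are $C^{1,\alpha}$ in the interior and continuous up to the boundary \cite{HL}, see also \cite{MY}.
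\end{proof}

\paragraph{Proof of Theorem \ref{trmex} assuming Theorem \ref{trm3}.}
(i) Since $\underline u\in C^1(\Omega)$ is not constant, there are $x_0\in\Omega$ and $s=\pm1$ with $\nabla\underline u(x_0)\ne0$ and $sJ\underline u(x_0)\le0$. Theorem \ref{trm3} gives $m_s<m_0+\Lambda$, and $m_s$ is attained by Proposition \ref{propbasic}(b).

(ii) Take $k$ as in Proposition \ref{propbasic}(b), so that $k\neq d$. Let $u$ be a minimizer in $\W_k$ and let $s$ be the sign of $d-k$. By Proposition \ref{propbasic}(a),
$$m_{k+s}\ge m_d-\Lambda(|d-k|-1)=E(u)+\Lambda.$$
Therefore \eqref{nonqr} fails at every point of $\Omega$, which is \eqref{qr}.

(iii) This follows from (ii) and Lemma \ref{lemmaqr} below. \hfill$\square$

\paragraph{Proof of Corollary \ref{cor} assuming Theorems \ref{trm3} and \ref{trm4}.}
The differential of $g_\ve$ has rank one wherever the normal to $\de\Omega$ is not parallel to the $x_1$-axis. Thus for $n=3$ Theorem \ref{trmex}(iii) applies. For $n\ge4$ we have $m_{\pm1}\le m_0+\Lambda<E(v)$ for every $v\in\W_{\pm1}$, by Proposition \ref{propbasic}(a) and Theorem \ref{trm4}. The last assertion now follows from Theorems \ref{trmBC} and \ref{trmex}(i). \hfill$\square$

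\begin{lemma}\label{lemmaqr}
Let $n=3$ and let the differential of $g$ have rank one at $x_0\in\de\Omega$. Then no $u\in\W\cap C^0(\bar\Omega)$ satisfies \eqref{qr}, whatever $K>0$ and $s=\pm1$ are.
\end{lemma}

\begin{proof}
We use Reshetnyak's theorem (see \cite{rick}): if $G\subset\R^3$ is a domain and a non-constant $w\in W^{1,3}(G,\R^3)$ satisfies
\begin{equation}\label{qrw}
|\nabla w|^3\le K'\det\nabla w\quad\text{a.e.}
\end{equation}
for some $K'>0$, then $w$ is continuous and the preimage of each point is discrete.

Suppose that $u$ exists. In suitably oriented charts around $x_0$ and $g(x_0)$ it becomes a map $w$ satisfying \eqref{qrw} on a half-ball $B_{r_0}^+=B_{r_0}\cap\{x_3>0\}$. Its trace on $\{x_3=0\}$ is a smooth map $h$, and we can arrange that
$$h(x_1,x_2)=(x_1,0,0)+O(|x|^2).$$
Regard $h$ as independent of $x_3$. The map $\tilde w:=w-h$ vanishes on $\{x_3=0\}$, and \eqref{qrw} with Young's inequality gives $|\nabla\tilde w|^3\le C\det\nabla\tilde w+C'$. For $0\le\eta\in C_c^\infty(B_r)$, $r\le r_0$, an integration by parts yields
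$$\int_{B_r^+}\eta^3\det\nabla\tilde w\,dx\le C\int_{B_r^+}\eta^2|\nabla\eta||\tilde w||\nabla\tilde w|^2dx.$$
Using Young's inequality again we arrive at
\begin{equation}\label{cacc}
\int_{B^+_{r/2}}|\nabla w|^3dx\le CN(r)^3,\qquad N(r):=r+r^{-1}\|w\|_{L^3(B_r^+)}.
\end{equation}
There are $r_j\to0$ with $N(r_j)\le8N(r_j/4)$. Otherwise $4^{-i}r\le N(4^{-i}r)\le8^{-i}N(r)$ for some $r>0$ and all $i$, which is absurd.

By \eqref{cacc} the maps $w_j(x):=w(r_jx)/N(r_j)$ are bounded in $W^{1,3}(B_{1/2}^+)$. Along a subsequence they converge to some $w_\infty$, weakly in $W^{1,3}$ and strongly in $L^3$, while $r_j/N(r_j)\to c\in[0,1]$. The trace of $w_\infty$ on $\{x_3=0\}$ is $(cx_1,0,0)$, and by the choice of $r_j$
\begin{equation}\label{nontriv}
\frac c4+4\|w_\infty\|_{L^3(B_{1/4}^+)}\ge\frac18.
\end{equation}
Since the Jacobians converge in the sense of distributions, $w_\infty$ satisfies \eqref{qrw}. Extend it to $B_{1/2}$ by reflecting the third coordinate both in the domain and in the target. The extension lies in $W^{1,3}$, satisfies \eqref{qrw}, and vanishes on the $x_2$-axis. By Reshetnyak's theorem it is identically zero. Then also $c=0$, contradicting \eqref{nontriv}.
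\end{proof}

\section{Proof of Theorem \ref{trm3}}\label{sec3}

In this section $n=3$. We first construct a neck between two linear maps, and then use it to join $u$ to a bubble. Passing from the length to the true energy will amount to stretching angles by the factor
$$\kappa:=\sqrt{6/5}.$$
The construction succeeds because
\begin{equation}\label{numeric}
\arccos\frac1{\sqrt3}<\ph^*:=\frac{\pi}{3\kappa}.
\end{equation}
To check this, note that $\arccos\frac1{\sqrt3}=\frac\pi4+\frac12\arcsin\frac13$ and $\sin0.34>0.34-\frac{0.34^3}6>\frac13$. Hence $\arccos\frac1{\sqrt3}<0.9554$. Moreover $3\kappa<3.2864$, and $0.9554\cdot3.2864<3.14$.

\subsection{A neck between two linear maps}

For a path of $3\times3$ matrices $M(t)$, $t\in[0,T]$, the map $e^t\omega\mapsto M(t)\omega$ on the annulus $B_{e^T}\setminus B_1$ has energy
$$\mathcal N(M):=4\pi\int_0^T\Big[\big(|M|^2-|M\omega|^2+|\dot M\omega|^2\big)^{\frac32}\Big]dt,$$
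where, as always, square brackets denote the mean over $\omega$.

\begin{lemma}\label{lemmaneck}
Let $R\in O(3)$ and $A\in\R^{3\times3}\setminus\{0\}$. Assume that $R^TA$ is symmetric and $\ph_0:=\angle(A,R)<\ph^*$. Then there are $T\ge0$ and a smooth path $M$ with
$$M(0)=\frac R{\sqrt3},\qquad M(T)=\frac A{|A|},\qquad \mathcal N(M)\le\frac{8\pi}3\sin\frac{3\kappa\ph_0}2<\frac{8\pi}3.$$
\end{lemma}

\begin{proof}
If $\ph_0=0$ take $T=0$, so let $\ph_0>0$. Multiplying on the left by $R^T$ we may assume $R=I$. Then $A/|A|=P(\ph_0)$, where
$$P(\ph):=\cos\ph\,\frac I{\sqrt3}+\sin\ph\,N$$
and $N$ is symmetric with $\tr N=0$, $|N|=1$.

Since $3\kappa\ph_0<\pi$, the segment from $1$ to $e^{3i\kappa\ph_0}$ in $\mathbb C$ avoids the origin. Write its points as $z=\rho^3e^{3i\kappa\ph}$ with $\rho>0$ and $0\le\ph\le\ph_0$. Parametrize it by $t\in[0,T]$ so that the curve $(\log\rho,\ph)$ has unit speed. Thus for some function $\psi(t)$
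$$\dot\rho=\rho\cos\psi,\qquad\dot\ph=\sin\psi.$$
Set $M:=\rho P(\ph)$. Then $\dot M=\rho P(\ph+\psi)$, and
$$|M|^2-|M\omega|^2+|\dot M\omega|^2=\rho^2(1+\omega\cdot D\omega),\qquad D:=P(\ph+\psi)^2-P(\ph)^2.$$
From $P(\ph)^2=\frac I3+\sin^2\ph\,(N^2-\frac I3)+\sin(2\ph)\frac N{\sqrt3}$ we get
$$D=\sin\psi\left(\sin(2\ph+\psi)\Big(N^2-\frac I3\Big)+\cos(2\ph+\psi)\frac{2N}{\sqrt3}\right).$$
A trace-free $3\times3$ matrix satisfies $\tr N^4=\frac12(\tr N^2)^2$, so $|N^2-\frac I3|^2=\frac16$. By the triangle and Cauchy-Schwarz inequalities
$$|D|^2\le\Big(\frac16+\frac43\Big)\sin^2\psi=\frac32\sin^2\psi.$$
As $D$ is symmetric and trace-free, the function $q(\omega):=\omega\cdot D\omega\ge-1$ on $S^2$ has $[q]=0$ and $[q^2]=\frac2{15}|D|^2\le\frac15\sin^2\psi$. Consequently
$$\big[(1+q)^{\frac32}\big]\le[1+q]^{\frac12}\big[(1+q)^2\big]^{\frac12}\le\Big(1+\frac{\sin^2\psi}5\Big)^{\frac12}=(\cos^2\psi+\kappa^2\sin^2\psi)^{\frac12}=\frac{|\dot z|}{3\rho^3}.$$
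Therefore $\mathcal N(M)\le\frac{4\pi}3\int_0^T|\dot z|dt=\frac{4\pi}3|e^{3i\kappa\ph_0}-1|$, which is the claim.
\end{proof}

\subsection{Proof of Theorem \ref{trm3} completed}

Thanks to \eqref{numeric} we can define $K>0$ by
$$1-2K^{-\frac13}=\sqrt3\cos\ph^*.$$
Assume $x_0=0$. Let $\Pi:\R^3\cup\{\infty\}\to S^3$ be an inverse stereographic projection with $\Pi(0)=u(0)$, $J\Pi>0$ and conformal factor $(1+|y|^2/4)^{-1}\le1$. Near $0$ write $u=\Pi\circ U$ and set $A:=\nabla U(0)$. Then \eqref{nonqr} reads $|A|^3>Ks\det A$. In particular $A\ne0$.

We first choose the position of the bubble. Write $A=O_1\diag(\sigma_1,\sigma_2,\sigma_3)O_2$ with $O_1,O_2\in O(3)$ and $\sigma_1\ge\sigma_2\ge\sigma_3\ge0$. Set $R:=O_1\diag(1,1,\tau)O_2$, where $\tau=\pm1$ is such that $\det R=-s$. Then $R^TA$ is symmetric and $\langle A,R\rangle=\sigma_1+\sigma_2+\tau\sigma_3$. If $\tau=1$, this is at least $|A|$. If $\tau=-1$, then $\sigma_3^3\le\sigma_1\sigma_2\sigma_3=s\det A<|A|^3/K$, so that
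$$\langle A,R\rangle\ge|A|-2\sigma_3>(1-2K^{-\frac13})|A|.$$
In both cases $\ph_0:=\angle(A,R)<\ph^*$. Let $M$ and $T$ be given by Lemma \ref{lemmaneck}.

Fix a smooth $\chi$ with $\chi=0$ on $B_1$ and $\chi=1$ outside $B_2$. For small $\delta>0$ set $r_\delta:=\delta e^{-T}$, and define $v_\delta:=u$ outside $B_{2\delta}$ and $v_\delta:=\Pi\circ V_\delta$ in $B_{2\delta}$, where
$$V_\delta(x):=\begin{cases}
\dfrac{\delta|A|}{\sqrt3}\,\dfrac{r_\delta Rx}{|x|^2}&\text{for }|x|\le r_\delta,\\[3mm]
\delta|A|\,M\Big(\log\dfrac{|x|}{r_\delta}\Big)\dfrac x{|x|}&\text{for }r_\delta\le|x|\le\delta,\\[3mm]
Ax+\chi(x/\delta)(U(x)-Ax)&\text{for }\delta\le|x|\le2\delta.
\end{cases}$$
The pieces match, so $v_\delta\in\W$. Put $b:=\frac{4\pi}3|A|^3$ and let $\delta\to0$.

On $B_{2\delta}\setminus B_\delta$ both $|\nabla u|$ and $|\nabla v_\delta|$ equal $|A|+o(1)$, so the two energies differ there by $o(\delta^3)$. Likewise $E(u;B_\delta)=b\delta^3+o(\delta^3)$. Since $\Pi$ does not increase lengths, Lemma \ref{lemmaneck} gives
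$$E(v_\delta;B_\delta\setminus B_{r_\delta})\le2b\delta^3\sin\frac{3\kappa\ph_0}2.$$
Finally $v_\delta$ maps $B_{r_\delta}$ conformally and bijectively onto the complement of $\Pi(\bar B_{\delta|A|/\sqrt3})$. Its energy there is $3^{3/2}$ times the volume of the image, that is
$$E(v_\delta;B_{r_\delta})=\Lambda-b\delta^3+o(\delta^3).$$
Altogether
$$E(v_\delta)\le E(u)+\Lambda-2b\Big(1-\sin\frac{3\kappa\ph_0}2\Big)\delta^3+o(\delta^3)<E(u)+\Lambda$$
for small $\delta$. The inversion reverses orientation, so on $B_{r_\delta}$ the sign of $Jv_\delta$ is $-\det R=s$. Hence the integer $\deg v_\delta-\deg u$ equals $s+O(\delta^3)$, and $v_\delta\in\W_{d+s}$ for small $\delta$. \hfill$\square$

\section{Proof of Theorem \ref{trm4}}\label{sec4}

We regard the restrictions of a map to concentric spheres as a curve in a Hilbert space, and bound the energy from below by a length of this curve. A map of non-zero degree has mean zero on some sphere (Lemma \ref{lemmabal}). If its energy is close to $\Lambda$, it is almost conformal near that sphere (Lemma \ref{lemmaconf}), while on a large concentric sphere it agrees with $u_\ve$. In between, the curve has to turn by almost $\pi/3$. We will see that the first $\pi/6$ of this turn completes the energy of the bubble (Lemma \ref{lemmain}), and that the last $\pi/(2n)$ costs the whole energy of $u_\ve$ (Lemma \ref{lemmaout}). Since $\frac\pi6+\frac\pi{2n}<\frac\pi3$ for $n\ge4$, all errors can be absorbed in the angles.

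\subsection{The energy needed to turn}

Let $H:=L^2(S^{n-1},\R^{n+1})$, with $\|f\|^2:=[\,|f|^2]$. For an interval $I$ and a map $f:I\times S^{n-1}\to\R^{n+1}$ locally of class $W^{1,n}$ set
$$\E(f;I):=\int_I\int_{S^{n-1}}\big(|\de_tf|^2+|\nabla_\omega f|^2\big)^{\frac n2}d\omega\,dt.$$
If $f(t,\omega)=v(a+re^t\omega)$, this is the energy of $v$ on the corresponding annulus. The curve $t\mapsto f(t)\in H$ is locally absolutely continuous. By Jensen's inequality, the Poincar\'e inequality $\|\nabla_\omega f\|^2\ge(n-1)\|f^\circ\|^2$, and the inequality between arithmetic and geometric means,
\begin{equation}\label{length}
\E(f;I)\ge|S^{n-1}|\int_I\big(\|\dot f\|^2+(n-1)\|f^\circ\|^2\big)^{\frac n2}dt\ge c_n\int_I\|f^\circ\|^{n-1}\|\dot f\|\,dt,
\end{equation}
where $c_n:=n^{\frac n2}|S^{n-1}|$. If equality holds throughout \eqref{length}, then for a.e.\ $t\in I$
\begin{equation}\label{equality}
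f^\circ(t)\text{ is the restriction of a linear map,}\qquad\|\dot f(t)\|=\|f^\circ(t)\|.
\end{equation}
In that case, by Gr\"onwall's lemma, $f^\circ(t)$ vanishes either for all $t\in \bar I$ or for none.

Where $f^\circ\ne0$ we set $\hat f:=f^\circ/\|f^\circ\|$. Then
\begin{equation}\label{polar}
\|\dot f\|^2=\Big|\frac d{dt}[f]\Big|^2+\Big(\frac d{dt}\|f^\circ\|\Big)^2+\|f^\circ\|^2\Big\|\frac d{dt}\hat f\Big\|^2.
\end{equation}
The angle $\ph(t)$ between $f^\circ(t)$ and any fixed non-zero vector satisfies $|\dot\ph|\le\|\frac d{dt}\hat f\|$.

\begin{lemma}\label{lemmaout}
Let $f\in W^{1,n}((t_1,t_2)\times S^{n-1},\R^{n+1})$ with $f^\circ(t_2)\ne0$. Assume that $f^\circ(t_1)=0$ or $\angle(f^\circ(t_1),f^\circ(t_2))\ge\frac\pi{2n}$. Then
$$\E(f;(t_1,t_2))\ge\frac{c_n}n\|f^\circ(t_2)\|^n.$$
\end{lemma}

\begin{proof}
Set $\ph(t):=\angle(f^\circ(t),f^\circ(t_2))$. Increasing $t_1$, we may assume that $f^\circ\neq0$ on $(t_1,t_2]$ and that either $f^\circ(t_1)=0$ or $\ph(t_1)=\frac\pi{2n}$. The curve $z:=\frac1n\|f^\circ\|^ne^{in\ph}$ starts on the imaginary axis and ends at $\frac1n\|f^\circ(t_2)\|^n$. By \eqref{polar} we have $|\dot z|\le\|f^\circ\|^{n-1}\|\dot f\|$, and \eqref{length} gives the claim.
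\end{proof}

Now let $f$ take values in $S^n$. Then $|[f]|^2+\|f^\circ\|^2=1$, so there is a locally absolutely continuous $\theta(t)\in[0,\frac\pi2]$ with
$$|[f]|=\cos\theta,\qquad\|f^\circ\|=\sin\theta.$$
We have $|\dot\theta|\le\|\dot f\|$. More precisely, where $\theta>0$, \eqref{polar} gives
\begin{equation}\label{polar2}
\|\dot f\|^2\ge\dot\theta^2+\sin^2\theta\,\Big\|\frac d{dt}\hat f\Big\|^2.
\end{equation}
Set $F(\theta):=\int_0^\theta\sin^{n-1}\alpha\,d\alpha$, and observe that $c_nF(\frac\pi2)=\frac\Lambda2$. From \eqref{length} we obtain
\begin{equation}\label{radial}
\E(f;(t_1,t_2))\ge c_n|F(\theta(t_1))-F(\theta(t_2))|.
\end{equation}

\begin{lemma}\label{lemmain}
Let $f\in W^{1,n}((t_1,t_2)\times S^{n-1},S^n)$ with $f^\circ\ne0$ on $[t_1,t_2)$, and let $\theta_1:=\theta(t_1)$ satisfy $n\cos\theta_1\ge3$. Assume that $f^\circ(t_2)=0$ or $\angle(f^\circ(t_1),f^\circ(t_2))=\frac\pi6$. Then
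$$\E(f;(t_1,t_2))>c_nF(\theta_1).$$
\end{lemma}

\begin{proof}
For $\theta\le\theta_1$ we have
$$\sin^n\theta=n\int_0^\theta\sin^{n-1}\alpha\cos\alpha\,d\alpha\ge3F(\theta).$$
Hence $G(t):=F(\min\{\theta(t),\theta_1\})$ satisfies $3G\le\sin^n\theta$ for all $t$. Set $\ph(t):=\angle(f^\circ(t_1),f^\circ(t))$ and $z:=Ge^{3i\ph}$. By \eqref{polar2},
$$|\dot z|^2=\dot G^2+9G^2\dot\ph^2\le\sin^{2n-2}\theta\,(\dot\theta^2+\sin^2\theta\,\dot\ph^2)\le\|f^\circ\|^{2n-2}\|\dot f\|^2.$$
Now $z(t_1)=F(\theta_1)$ and $z(t_2)=iG(t_2)$, so \eqref{length} yields
$$\E(f;(t_1,t_2))\ge c_n\sqrt{F(\theta_1)^2+G(t_2)^2}.$$
This proves the claim if $f^\circ(t_2)\ne0$. If $f^\circ(t_2)=0$, then $f^\circ$ vanishes at $t_2$ but not at $t_1$. Equality cannot then hold throughout \eqref{length}, and the claim follows again.
\end{proof}

\subsection{Locating the bubble}

By translation and scaling (a translation changes $u_\ve$ only by a rotation of $S^n$) we assume from now on that
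$$0\in\Omega,\qquad\diam\Omega=1,\qquad0<\ve\le\frac1{10}.$$
Every $v\in\W$ is extended by $u_\ve$ to $\R^n\setminus\Omega$. The next lemma uses the familiar principle that local averages detect the degree, as in \cite{SU,BN}.

\begin{lemma}\label{lemmabal}
If $v\in\W\cap C^0(\bar\Omega)$ and $\deg v\ne0$, then $v$ has mean zero on $\de B_r(a)$ for some $a\in B_4$ and $r\in(0,2)$.
\end{lemma}

\begin{proof}
The map $h(a,r):=[v(a+r\,\cdot)]$ is continuous on $\bar B_4\times[0,2]$, and $h(\cdot,0)=v$. On $B_{10}\setminus\Omega$ we have $v\cdot e_0\ge\cos1>\frac12$. If $|a|=4$, then $\de B_r(a)$ misses $\Omega$, and $h\cdot e_0>0$. If $r=2$, then $\de B_r(a)\cap\Omega$ lies in a cap of angular radius less than $\pi/3$. The sphere contains three disjoint caps of this size, so $h\cdot e_0>\frac23\cdot\frac12-\frac13=0$.

Suppose that $h$ never vanishes. Then $h/|h|$ is a homotopy from $v|_{\bar B_4}$ to a map which omits $-e_0$, and it omits $-e_0$ on $\de B_4$ at all times. So the Brouwer degree of $v|_{B_4}$ at $-e_0$ is zero. But this degree equals $\deg v$, because $u_\ve$ omits $-e_0$ on $\bar B_4$. Hence $h$ has a zero, necessarily in $B_4\times(0,2)$.
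\end{proof}

Assume now that Theorem \ref{trm4} fails for some $n\ge4$. Then there are $\ve_j\to0$, domains $\Omega_j$ normalized as above, and maps $v_j$ with boundary values $g_{\ve_j}$, degree $d_j\ne0$ and
$$E(v_j;\Omega_j)\le\Lambda+\ve_j^n|\Omega_j|.$$
The infimum $m_{d_j}$ is attained: either $v_j$ attains it, or $m_{d_j}<m_0+\Lambda$ and Proposition \ref{propbasic}(b) applies. We may therefore take $v_j$ to be a minimizer, hence continuous by Proposition \ref{propbasic}(c). Let $a_j$, $r_j$ be given by Lemma \ref{lemmabal}, and set
$$f_j(t,\omega):=v_j(a_j+r_je^t\omega),\qquad t\le T_j:=\log\frac6{r_j}.$$
Notice that $T_j>\log3>1$ and $\bar\Omega_j\subset B_6(a_j)\subset B_{10}$. Writing $\theta_j$ for the function $\theta$ associated with $f_j$, we have
\begin{equation}\label{contra}
\E(f_j;(-\infty,T_j))\le\Lambda+\ve_j^n|B_6|,\qquad\theta_j(0)=\frac\pi2,\qquad\theta_j(T_j)\to0.
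\end{equation}
By the first inequality in \eqref{length}, $\sin^n\theta_j$ is integrable on $(-\infty,0)$. Thus $\theta_j\to0$ along a sequence $t\to-\infty$, and \eqref{radial} gives
\begin{equation}\label{core}
\E(f_j;(-\infty,0))\ge\frac\Lambda2,\qquad\E(f_j;(0,1))\ge\frac\Lambda2-c_nF(\theta_j(1)).
\end{equation}

\begin{lemma}\label{lemmaconf}
Along a subsequence $\cos\theta_j(1)\to\tanh1$ and $\hat f_j(1)\to O\omega$ in $H$, where $O:\R^n\to\R^{n+1}$ is a linear isometry.
\end{lemma}

\begin{proof}
By \eqref{radial} and \eqref{contra}, $\E(f_j;(1,T_j))\ge c_nF(\theta_j(1))-o(1)$. Together with \eqref{contra} and the first bound in \eqref{core}, this gives
$$\E(f_j;(0,1))\le\frac\Lambda2-c_nF(\theta_j(1))+o(1).$$
Along a subsequence $f_j$ converges weakly in $W^{1,n}((0,1)\times S^{n-1})$ to an $S^n$-valued map $f$. By compactness of the trace, $f_j(t)\to f(t)$ in $H$ for $t=0,1$. Hence $\theta(0)=\frac\pi2$ and
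$$\E(f;(0,1))\le c_n\big(F(\theta(0))-F(\theta(1))\big)=-c_n\int_0^1\sin^{n-1}\theta\,\dot\theta\,dt\le c_n\int_0^1\|f^\circ\|^{n-1}\|\dot f\|dt.$$
So equality holds here and in \eqref{length}. It follows that \eqref{equality} holds, that $\theta>0$ on $[0,1]$, and that $-\dot\theta=\|\dot f\|=\sin\theta$ a.e. Therefore $\cos\theta(t)=\tanh t$. By \eqref{polar2}, $\hat f$ does not depend on $t$, so $\hat f(t)=\hat f(0)=f(0)$. This function is linear in $\omega$ by \eqref{equality} and takes values in $S^n$, hence it is the restriction of a linear isometry.
\end{proof}

\subsection{Proof of Theorem \ref{trm4} completed}

Lemma \ref{lemmaout} will recover the exact energy of a \emph{linear} map, and $u_\ve$ is not linear. To avoid any loss, we straighten the relevant arc of $S^n$ by replacing a thin equatorial band with a cylinder.

\begin{lemma}\label{lemmaPhi}
There is a map $\Phi_\ve:S^n\to\R^{n+1}$, $1$-Lipschitz for the geodesic distance, such that
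\begin{equation}\label{straight}
\Phi_\ve(u_\ve(x))=\ve x_1e_1+\cos(10\ve)e_0\quad\text{for }x\in\bar B_{10},
\end{equation}
and such that for every measurable $f:S^{n-1}\to S^n$
\begin{equation}\label{close}
\|(\Phi_\ve\circ f)^\circ-f^\circ\|\le C\ve\|f^\circ\|,
\end{equation}
with an absolute constant $C$.
\end{lemma}

\begin{proof}
Write $y\in S^n$ as $y=\sin\alpha\,e_1+\cos\alpha\,\zeta$, with $|\alpha|\le\frac\pi2$ and $\zeta$ a unit vector orthogonal to $e_1$. The round metric is $d\alpha^2+\cos^2\alpha\,d\zeta^2$. With $\alpha_0:=10\ve\le 1$ set
$$\Phi_\ve(y):=\begin{cases}\alpha e_1+\cos\alpha_0\,\zeta&\text{if }|\alpha|\le\alpha_0,\\ y\pm(\alpha_0-\sin\alpha_0)e_1&\text{if }\pm\alpha\ge\alpha_0.\end{cases}$$
This map is continuous and satisfies \eqref{straight}. On the band $\{|\alpha|\le\alpha_0\}$ it induces the metric $d\alpha^2+\cos^2\alpha_0\,d\zeta^2$, and on each of the two caps it is a translation. So it is $1$-Lipschitz.

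The differential of $\Psi(y):=\Phi_\ve(y)-y$ is $O(\alpha_0)$ on the band and zero on the caps. Hence $|\Psi(y)-\Psi(y')|\le C\ve|y-y'|$ on $S^n$. Since $2\|f^\circ\|^2$ is the mean of $|f(\omega)-f(\omega')|^2$ over $S^{n-1}\times S^{n-1}$, and likewise for $\Psi\circ f$, we get \eqref{close}.
\end{proof}

Set $Y_j:=\Phi_{\ve_j}\circ f_j$, so that $\E(Y_j;I)\le\E(f_j;I)$ for every interval $I$. Let $\xi(\omega):=\sqrt n\,\omega_1e_1$, a unit vector of $H$. By \eqref{straight},
\begin{equation}\label{end}
Y_j^\circ(T_j)=\frac{6\ve_j}{\sqrt n}\,\xi,\qquad\frac{c_n}n\|Y_j^\circ(T_j)\|^n=\ve_j^n|B_6|.
\end{equation}
By \eqref{close}, for large $j$ the vectors $Y_j^\circ(t)$ and $f_j^\circ(t)$ vanish for the same values of $t$, and for all other values
\begin{equation}\label{angleY}
\angle(Y_j^\circ(t),f_j^\circ(t))\le C\ve_j.
\end{equation}
The scalar product of $O\omega$ and $\xi$ in $H$ is one entry of $O$ divided by $\sqrt n$, so it is at most $\frac1{\sqrt n}\le\frac12$. Since also $\tanh1>\frac34$ and $n\ge 4$, Lemma \ref{lemmaconf} shows that for large $j$
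\begin{equation}\label{start}
f_j^\circ(1)\neq0,\qquad n\cos\theta_j(1)\ge3,\qquad\angle(f_j^\circ(1),\xi)\ge\frac\pi3-o(1).
\end{equation}

From \eqref{end}--\eqref{start} we get $\angle(f_j^\circ(1),f_j^\circ(T_j))\ge\frac\pi3-o(1)$. Hence for large $j$ there is a first time $t_j\in(1,T_j)$ at which either $f_j^\circ(t_j)=0$ or $\angle(f_j^\circ(1),f_j^\circ(t_j))=\frac\pi6$. Lemma \ref{lemmain} gives
\begin{equation}\label{middle}
\E(f_j;(1,t_j))>c_nF(\theta_j(1)).
\end{equation}
At the same time $t_j$, either $Y_j^\circ(t_j)=0$, or by \eqref{angleY} and \eqref{start}
$$\angle(Y_j^\circ(t_j),\xi)\ge\frac\pi3-\frac\pi6-o(1)>\frac\pi8\ge\frac\pi{2n}.$$
In both cases Lemma \ref{lemmaout} applies to $Y_j$, and with \eqref{end} it yields
\begin{equation}\label{outer}
\E(f_j;(t_j,T_j))\ge\E(Y_j;(t_j,T_j))\ge\ve_j^n|B_6|.
\end{equation}
Adding \eqref{core}, \eqref{middle} and \eqref{outer} we obtain
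$$\E(f_j;(-\infty,T_j))>\Lambda+\ve_j^n|B_6|,$$
which contradicts \eqref{contra}. \hfill$\square$

\section{Further open problems}

The constant $K$ produced by our proof is very large, because the margin in \eqref{numeric} is small. In dimension two the corresponding condition is conformality.

\begin{OP}
What is the least constant $K$ for which Theorem \ref{trm3} holds?
\end{OP}

The proof of Theorem \ref{trm4} leaves some room in the angles, but it uses the explicit form of $u_\ve$ through Lemma \ref{lemmaPhi}.

\begin{OP}
Let $n\ge4$ and let $\ve$ be small. Does the conclusion of Theorem \ref{trm4} persist for all $g$ in a neighbourhood of $g_\ve$ in $C^\infty(\de\Omega,S^n)$?
\end{OP}

\end{document}
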